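\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{alg}{Algorithm}
\newtheorem*{rmk}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\LCS}{\mathrm{LCS}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\LM}{\operatorname{LM}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
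\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title{Polynomial-Time Decoding of Reed--Solomon Codes from Insertions and Deletions up to the Half-Singleton Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give Reed--Solomon codes of any constant rate up to $1/2$ that meet the half-Singleton bound exactly and can be decoded in polynomial time. More precisely, we sample a code of length $n$ and dimension $k$ together with a decoder that corrects every pattern of $n-2k+1$ insertions and deletions in expected polynomial time. Earlier polynomial-time decoders for a constant fraction of such errors required $k=O(1)$. We also construct, deterministically, Reed--Solomon codes that can be list decoded in polynomial time from $n-k-\eps n$ deletions and any linear number of insertions. Both results follow from an algorithm that list recovers these codes up to capacity from input lists of size $\Omega_\eps(n)$. The fields are large: a symbol has $\poly(n)$ bits.

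Our evaluation points are truncated power series that solve a common differential equation. Differentiating one received symbol then gives evaluations of many related polynomials of low degree, so an ordinary Reed--Solomon code behaves like a multiplicity code. We combine this with a new pruning algorithm for subspace designs whose running time is polynomial in the input list size.
\end{abstract}

\section{Introduction}

An error-correcting code adds redundancy to data so that the data survives corruption. The classical theory deals with substitutions and erasures, which leave every symbol in its place. Insertions and deletions (\emph{insdel} errors), studied since Levenshtein \cite{Lev66}, also destroy the positions. The receiver may hold many correct symbols without knowing which coordinates they came from. Such errors occur in channels with imperfect timing and in DNA-based storage.

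Linear codes pay a price in this model. A linear code of length $n$ and dimension $k$ corrects at most $n-2k+1$ insdel errors. This is the \emph{half-Singleton bound} of Cheng, Guruswami, Haeupler, and Li \cite{CGHL21}. Reed--Solomon (RS) codes are as good as the bound allows: they attain it over exponentially large fields \cite{CST23} and approach it over fields of linear size \cite{CGLZ24}.

These results are combinatorial. They say that the received word determines the transmitted codeword, but they give no efficient way to find it. Con, Guo, Li, and Zhang \cite{CGLZ24} singled out efficient decoding as a crucial open question. To our knowledge, no family of RS codes of constant rate was known to be decodable in polynomial time from a constant fraction of insdel errors, however small the two constants.

This work gives such a family, and its decoder reaches the half-Singleton bound exactly.

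\subsection{Previous works}

\paragraph{Insdel codes.}
Over large constant alphabets, synchronization strings give efficient nonlinear codes near the Singleton bound \cite{HS21}. Efficient and asymptotically good linear codes appear in \cite{CGHL21,CST22}. These constructions place synchronization information inside the codeword, where the decoder can read it locally. In an RS code any $k$ coordinates take arbitrary values, so there is no local redundancy to read.

\paragraph{Reed--Solomon codes against insdel errors.}
We recall the definition.

\begin{defn}[Reed--Solomon code]
For distinct $\alpha_1,\dots,\alpha_n\in\F_q$ and $k<n$, let
\[
\RS_{n,k}(\alpha_1,\dots,\alpha_n):=\{(f(\alpha_1),\dots,f(\alpha_n)) : f\in\F_q[X],\ \deg f<k\}.
\]
\end{defn}

Con, Shpilka, and Tamo \cite{CST23} proved that some RS codes with $q=2^{O(n)}$ correct $n-2k+1$ insdel errors. Con, Guo, Li, and Zhang \cite{CGLZ24} proved that a random RS code with $q\ge n+2^{\poly(1/\eps)}k$ corrects $(1-\eps)n-2k+1$ of them. For $k=2$ there is an explicit optimal code with $q=O(n^3)$ \cite{CST24}. Analogues of these results are known for algebraic geometry codes \cite{VHT26} and for channels that also permute the coordinates \cite{ZSZG26}.

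\paragraph{Decoding algorithms.}
For $k=2$, optimal codes can be decoded in polynomial time \cite{Sin24,ZSZG26,FKZ26a}. For general $k$, Fan, Kuijper, and Zhu \cite{FKZ26b} give a sliding-window decoder that improves on brute force. The work closest to ours is that of Banerjee, Con, Wachter-Zeh, and Yaakobi \cite{BCWY25}. They reduce insdel decoding to \emph{list recovery}, the problem of finding all codewords $c$ with $c_i\in S_i$ for many $i$, given lists $S_1,\dots,S_n$. With the Guruswami--Sudan algorithm \cite{GS99}, this corrects $\tau$ errors in polynomial time when $\tau k=O(n)$. The obstacle is that a linear number of errors leads to lists of linear size, whereas at constant rate the Guruswami--Sudan algorithm handles only lists of constant size.

\paragraph{List recovery (Hamming errors).}
Folded RS codes and multiplicity codes, whose symbols are long vectors, can be list recovered from large lists. Guruswami and Wang \cite{GW13} confine the solutions to a subspace of small dimension, and Guruswami and Kopparty \cite{GK16} show that these codes give \emph{subspace designs}. Kopparty, Ron-Zewi, Saraf, and Wootters \cite{KRSW23} prune the subspace by guessing random coordinates, at a cost that is quasipolynomial in the input list size $\ell$ (see also \cite{Tam24,GG25}). Brakensiek, Chen, Dhar, and Zhang \cite{BCDZ26} proved that the number of solutions is polynomial in $\ell$, and asked for an algorithmic version of their bound. We use ideas from all of these works. Ordinary RS codes over prime fields were recently list decoded from Hamming errors up to capacity \cite{BCPZZ26,Jer26}, by a different method that we do not use.

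\subsection{Our results}

Our main result concerns unique decoding.

\begin{thm}[Unique decoding]\label{thm:unique}
Fix $R\in(0,1/2]$, and let $\max\{2,Rn\}\le k\le (n+1)/2$. There is a randomized $\poly(n)$-time algorithm that outputs an RS code of length $n$ and dimension $k$ over a field $\F_q$ with $\log q=O(n^8)$. With probability at least $1-2^{-n}$, the code corrects $n-2k+1$ insdel errors. In that case a decoder recovers the transmitted codeword from every pattern of at most $n-2k+1$ insdel errors. The decoder is always correct and runs in expected time $n^{O_R(1)}$.
\end{thm}

Randomness enters the construction only to guarantee the distance. For list decoding, the code is explicit. We write $\LCS(c,y)$ for the length of a longest common subsequence of $c$ and $y$.

\begin{thm}[List decoding]\label{thm:list}
There is a deterministic $\poly(n)$-time algorithm that outputs a field $\F_q$ with $\log q=O(n^7\log n)$ and distinct $\alpha_1,\dots,\alpha_n\in\F_q$ with the following property. Fix $\eps\in(0,1)$ and $C\ge1$, and let $k<n$. Given a word $y$ of length at most $Cn$, a randomized algorithm running in time $O_{\eps,C}(n^{O_\eps(1)})$ outputs, with probability at least $1-2^{-n}$, all $c\in\RS_{n,k}(\alpha_1,\dots,\alpha_n)$ with $\LCS(c,y)\ge k+\eps n$.
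\end{thm}

The radius is optimal up to $\eps n$, since any $k-1$ received symbols are consistent with at least $q$ codewords. Both theorems rest on the following one.

\begin{thm}[List recovery]\label{thm:recovery}
Let $\eps\in(0,1)$, and consider a code of Definition~\ref{def:code} below; these include the codes of Theorems~\ref{thm:unique} and~\ref{thm:list}. Given lists $S_1,\dots,S_n\subseteq\F_q$ with $\sum_i|S_i|\le\eps^3n^2/64$, a randomized algorithm outputs, with probability at least $1-2^{-n}$, all codewords $c$ with $c_i\in S_i$ for at least $k+\eps n$ indices $i$. Its running time is $n^{O(\eps^{-1}\log^2(2/\eps))}\poly(\log q)$.
\end{thm}

Our results do not settle the decoding question for the codes of \cite{CGLZ24}. Our evaluation points are structured, and our fields have size $2^{\poly(n)}$, which is larger than the $2^{O(n)}$ of \cite{CST23}. All running times count bit operations, and we have not optimized the exponents.

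\subsection{Proof overview}

An alignment of the codeword with the received word is a monotone path in a grid. At a coarse scale there are only constantly many such paths. After guessing one, each coordinate has on average $\eta n$ candidate symbols, for a constant $\eta$ as small as we like. So the task is to prove Theorem~\ref{thm:recovery}.

\paragraph{Warmup: points that solve a differential equation.}
Suppose for now that the code is defined over power series in $t$ with coefficients in a field $K$. Choose the points $\alpha_i(t)$ to be solutions of one equation,
\begin{equation}\label{eq:ideal}
(1+t\alpha)\,\alpha'=\lambda\alpha^2,
\end{equation}
with different initial values. A symbol $f(t,\alpha_i(t))$ can be differentiated in $t$. By the chain rule and \eqref{eq:ideal}, the result is, up to a known factor, the value at $\alpha_i$ of a polynomial $\delta f$. The operator $\delta$ does not depend on $i$, and it raises the degree in $X$ by at most one. One correct symbol therefore gives correct values of $f,\delta f,\dots,\delta^sf$, and we can afford $s=\Omega(\eps n)$. This is the information in one symbol of a multiplicity code of order $s$, obtained with no loss in rate. Interpolation as in \cite{GW13} now confines the solutions to a $K$-subspace of dimension at most $s$. A Wronskian argument as in \cite{GK16} shows that the code is a subspace design over $K$.

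\paragraph{Finite fields.}
A finite field $K[t]/(E)$ has no nonzero derivation, because reduction modulo $E$ does not commute with $d/dt$. We avoid the reduction by multiplying the received word by a scalar that makes all of its symbols polynomials of small degree. The parity checks of the code then hold in $K[t]$ itself.

A second difficulty is that polynomials solve \eqref{eq:ideal} only to finite precision, while the message has much larger degree in $t$. So we determine the message one power of $t$ at a time, keeping a subspace that contains the truncations of all solutions. Each step could multiply the dimension of this subspace by a constant. The subspace design property lets us shrink it back after every step.

\paragraph{Polynomial running time.}
We are left with a subspace of dimension $O(n)$. Guessing the symbols at a constant number of coordinates halves the dimension, but doing this $\log n$ times creates $n^{O(\log n)}$ branches. We merge the branches. After each round we replace the current subspace by a slightly larger one whose \emph{quotient} is again a subspace design. The argument of \cite{BCDZ26}, applied to the quotient, shows that only polynomially many cosets are consistent with the lists. The larger subspace is found by a non-commutative rank computation.

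\subsection{Future research directions}

\begin{enumerate}
\item \emph{Smaller fields.} Can an RS code of constant rate over a field of size $\poly(n)$ be decoded from a constant fraction of insdel errors in polynomial time? Our method needs the span of the received symbols to be a small part of the field.
\item \emph{Deterministic decoding.} The decoder uses randomness only to choose coordinates in Algorithm~\ref{alg:prune}. Can this choice be made deterministically?
\item \emph{Larger lists.} Extending Theorem~\ref{thm:recovery} to lists of size $O(n)$, with an arbitrary constant, would allow the channel to permute the coordinates as well.
\end{enumerate}

\section{Notation and Preliminaries}

Let $[n]=\{1,\dots,n\}$. We write $\log$ for the binary logarithm and $\Ent$ for entropy. Subspaces and dimensions are over a finite field $K$ unless stated otherwise. For $F\in K[t,X]$, let $\val F$ be the largest $v$ with $t^v\mid F$, where $\val 0=\infty$. Let $F\bmod t^\nu$ be $F$ with all terms divisible by $t^\nu$ removed. For a subspace $W$, let $W\bmod t^\nu$ be its image under this map. For $\alpha\in K[t]$, we abbreviate $F(t,\alpha(t))$ to $F(\alpha)$.

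A code \emph{corrects $\tau$ insdel errors} if no word is within $\tau$ insertions and deletions of two distinct codewords. Call two increasing sequences $I,J\in[n]^{2k-1}$ \emph{admissible} if $I_r=J_r$ for at most $k-1$ values of $r$. Let $P_{I,J}(X_1,\dots,X_n)$ be the determinant of the $V$-matrix of \cite{CST23,CGLZ24}, whose $r$-th row is
\[
(1,\ X_{I_r},\dots,X_{I_r}^{k-1},\ X_{J_r},\dots,X_{J_r}^{k-1}).
\]
Its total degree is at most $k(k-1)$. We use four known results.

\begin{lemma}[{\cite[Propositions 2.1 and 2.4]{CST23}; see also \cite[Section 2]{CGLZ24}}]\label{lem:cst}
Over every finite field, $P_{I,J}$ is a nonzero polynomial for every admissible pair. If $\alpha_1,\dots,\alpha_n$ are distinct and $P_{I,J}(\alpha_1,\dots,\alpha_n)\ne0$ for all admissible pairs, then $\RS_{n,k}(\alpha_1,\dots,\alpha_n)$ corrects $n-2k+1$ insdel errors.
\end{lemma}

\begin{thm}[Entropic Brascamp--Lieb inequality \cite{CDKSY13,CC09}; stated and proved in this form in \cite{BCDZ26}]\label{thm:bl}
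Let $\pi_1,\dots,\pi_n$ be linear maps on a finite-dimensional space $B$ over a finite field, and let $c>0$. Suppose that $\sum_i\dim\pi_i(B')\ge c\dim B'$ for all subspaces $B'\subseteq B$. Then $\sum_i\Ent(\pi_i(z))\ge c\,\Ent(z)$ for every random element $z$ of $B$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.5 and Corollary 1.7]{IQS18}}]\label{thm:iqs}
Given linear maps $\beta_1,\dots,\beta_r:Z_0\to Z_1$ over a finite field, one can compute in deterministic polynomial time a subspace $Z\subseteq Z_0$ that maximizes $\dim Z-\dim\sum_j\beta_j(Z)$.
\end{thm}

The cited result is stated for square matrices. The general case follows by padding with zeros.

\begin{thm}[\cite{Sho90}]\label{thm:shoup}
Given a finite field $K$ of characteristic $p$, an irreducible polynomial of degree $m$ over $K$ can be constructed in deterministic time $\poly(p,m,\log|K|)$.
\end{thm}

\section{Confining the Solutions to a Small Subspace}\label{sec:subspace}

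In this section we define the codes. We then show how to compute a subspace of small dimension that contains all solutions of a list recovery problem. All algorithms in this section are deterministic and run in time $\poly(n,\log|K|)$.

\subsection{The code}

Fix $n\ge2$ and set
\[
G=3n^2,\qquad M=9n^3,\qquad N=M-2n,\qquad m=9n^7+1,\qquad \lambda=2m.
\]
Note that $(n+1)G+1\le N\le M\le m$. Let $K$ be a finite field of characteristic $p>\lambda n$.

\begin{defn}[The code]\label{def:code}
A \emph{seed} is a tuple of distinct elements $a_1,\dots,a_n\in K$. Let $\alpha_i\in K[t]$ be the polynomial of degree less than $M$ with
\begin{equation}\label{eq:ode}
\alpha_i(0)=a_i,\qquad (1+t\alpha_i)\,\alpha_i'\equiv\lambda\alpha_i^2\pmod{t^{M-1}}.
\end{equation}
Let $\F_q=K[t]/(E)$, where $E$ is irreducible of degree $m$. The code of this seed is $\RS_{n,k}(\alpha_1,\dots,\alpha_n)$ over $\F_q$.
\end{defn}

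For $0\le u\le M-2$, comparing coefficients of $t^u$ in \eqref{eq:ode} expresses $u+1$ times the coefficient of $t^{u+1}$ in $\alpha_i$ in terms of earlier coefficients. As $p>M$, the polynomial $\alpha_i$ exists, is unique, and is easy to compute. The $\alpha_i$ are distinct in $\F_q$, since their degrees are less than $m$ and their constant terms differ.

For the rest of this section, fix integers $1\le k<A\le n$ and let $\Delta=A-k$. Here $A$ is the required agreement.

\subsection{Lifting to the polynomial ring}

Given lists $\tilde S_1,\dots,\tilde S_n\subseteq K[t]$, call $F\in K[t,X]$ a \emph{solution} if $\deg_XF<k$, $\deg_tF<m$, and $F(\alpha_i)\in\tilde S_i$ for at least $A$ indices $i$. These memberships are in $K[t]$, with no reduction modulo $E$. The next lemma is a form of Dirichlet's simultaneous approximation argument.

\begin{lemma}[Lifting]\label{lem:lift}
Given $S_1,\dots,S_n\subseteq\F_q$ with $\sum_i|S_i|\le n^2$, one can compute a nonzero $\theta\in\F_q$ and lists $\tilde S_i\subseteq K[t]$ with $|\tilde S_i|\le|S_i|$ that have the following property. If $f\in\F_q[X]$ has degree less than $k$ and $f(\alpha_i)\in S_i$ for at least $A$ indices, then $\theta f$ is the reduction modulo $E$ of a solution.
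\end{lemma}

\begin{proof}
For $z\in\F_q$, let $[z]\in K[t]$ be its representative of degree less than $m$. We look for $\beta\in\F_q$ with
\[
\deg[\beta y]<m-n^2M\qquad\text{for all }y\in S_1\cup\dots\cup S_n.
\]
This imposes at most $n^2\cdot n^2M<m$ homogeneous $K$-linear conditions on $\beta$, so we can find such a $\beta\neq0$. Let $\Pi=\prod_{i<j}(\alpha_i-\alpha_j)\in K[t]$, which is nonzero modulo $E$. Set $\theta=\Pi\beta$ and $\tilde S_i=\{\Pi\cdot[\beta y]:y\in S_i\}$.

Suppose that $y_i:=f(\alpha_i)$ lies in $S_i$ for all $i$ in a set $I$ of size $A$. Choose $I_0\subseteq I$ of size $k$ and let
\[
F=\sum_{i\in I_0}[\beta y_i]\cdot\Pi\cdot\prod_{j\in I_0\setminus\{i\}}\frac{X-\alpha_j}{\alpha_i-\alpha_j}.
\]
Each denominator cancels $k-1$ of the $\binom n2$ factors of $\Pi$. Hence $F\in K[t,X]$, and both $F$ and every $F(\alpha_l)$ have degree in $t$ less than $(m-n^2M)+\binom n2M\le m$. By Lagrange interpolation, $F$ reduces to $\theta f$ modulo $E$. So for $l\in I$, the polynomials $F(\alpha_l)$ and $\Pi\cdot[\beta y_l]$ are congruent modulo $E$. Both have degree less than $m$, so they are equal.
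\end{proof}

\subsection{A derivation and its leading monomials}

Define operators on $K[t,X]$ and on $K[t]$, respectively, by
\[
\delta=(1+tX)\,t\frac{\partial}{\partial t}+\lambda tX^2\frac{\partial}{\partial X},
\qquad
D_i=(1+t\alpha_i)\,t\frac{d}{dt}.
\]
Both are $K$-linear, and neither decreases $\val$. On monomials,
\begin{equation}\label{eq:monomial}
\delta(t^uX^e)=u\,t^uX^e+(u+\lambda e)\,t^{u+1}X^{e+1}.
\end{equation}
In particular, $\delta$ raises the degree in $X$ by at most one.

\begin{lemma}\label{lem:chain}
For nonzero $F\in K[t,X]$ and $r\ge0$, we have $(\delta^rF)(\alpha_i)\equiv D_i^r(F(\alpha_i))\pmod{t^{M+\val F}}$.
\end{lemma}

\begin{proof}
By the chain rule,
\[
D_i(F(\alpha_i))-(\delta F)(\alpha_i)=t\big((1+t\alpha_i)\alpha_i'-\lambda\alpha_i^2\big)\cdot\frac{\partial F}{\partial X}(\alpha_i).
\]
By \eqref{eq:ode}, this is divisible by $t^{M+\val F}$. The general case follows by induction on $r$, since $\delta$ and $D_i$ do not decrease $\val$.
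\end{proof}

Define the \emph{weight} of a monomial by $\wt(t^uX^e)=u-2e$. Order the monomials by weight, breaking ties by $e$. This total order $\prec$ is compatible with multiplication. The \emph{leading monomial} $\LM(F)$ of $F\ne0$ is its \emph{smallest} monomial, and $\lc(F)$ is the corresponding coefficient. Since $F$ has a monomial whose exponent of $t$ is $\val F$,
\begin{equation}\label{eq:wt}
\wt(\LM(F))\le\val F.
\end{equation}
Let
\[
\cP=\{F\in K[t,X]:\deg_tF<\lambda,\ \deg_XF<k\},\qquad \zeta(t^uX^e)=u+\lambda e\in K.
\]
As $p>\lambda k$, the map $\zeta$ is injective on the monomials of $\cP$. Write $\zeta(F)$ for $\zeta(\LM(F))$. By Gaussian elimination, every subspace of $\cP$ has a basis with distinct leading monomials, and such a basis extends to one of any larger subspace of $\cP$.

\begin{lemma}\label{lem:leading}
Let $x=tX$ and $\Gamma_r(z)=\prod_{j=0}^{r-1}(z+j(\lambda+1))$. For $F\ne0$, every monomial of $\delta^rF$ is $\succeq x^r\LM(F)$. The coefficient of $x^r\LM(F)$ in $\delta^rF$ is $\lc(F)\,\Gamma_r(\zeta(F))$.
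\end{lemma}

\begin{proof}
Let $\omega$ be a monomial. We have $\zeta(x\omega)=\zeta(\omega)+\lambda+1$. So by \eqref{eq:monomial}, $\delta^r\omega$ is $\Gamma_r(\zeta(\omega))\,x^r\omega$ plus a combination of the $x^j\omega$ with $j<r$. Since $\wt(x)=-1$, these satisfy $x^j\omega\succ x^r\omega$. Now sum over the monomials of $F$.
\end{proof}

\subsection{The subspace design property}

The next lemma adapts the Wronskian argument of \cite{GK16}. It applies to approximate zeros, which we need because we work with truncated messages.

\begin{lemma}[Subspace design]\label{lem:design}
Let $W\subseteq\cP$ be a subspace of dimension $d\le n$. For $i\in[n]$, let $H_i\subseteq W$ be a subspace in which every nonzero $F$ satisfies $\val F(\alpha_i)\ge\val F+G$. Then
\[
\sum_{i=1}^n\dim H_i\le(k+d)\,d.
\]
\end{lemma}

\begin{proof}
Assume $d\ge1$. For a basis $F_1,\dots,F_d$ of $W$, let
\[
\Wr=\det\big(\delta^rF_j\big)_{0\le r<d,\ 1\le j\le d}.
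\]
A change of basis multiplies $\Wr$ by a nonzero element of $K$. Its degree in $X$ is at most $d(k-1)+\binom d2\le(k+d)d$.

Fix $i$ and let $h=\dim H_i$. Choose the basis so that its leading monomials are distinct and $F_1,\dots,F_h$ span $H_i$. Let $v=\sum_j\val F_j$, so that $t^v\mid\Wr$.

We first bound $\val\Wr$ from above. By Lemma~\ref{lem:leading}, the coefficient of $x^{\binom d2}\prod_j\LM(F_j)$ in $\Wr$ is
\[
\prod_j\lc(F_j)\cdot\det\big(\Gamma_r(\zeta(F_j))\big)_{r,j}.
\]
Each $\Gamma_r$ is monic of degree $r$, so the last factor is the Vandermonde determinant of the distinct elements $\zeta(F_j)$. The coefficient is therefore nonzero. By \eqref{eq:wt}, the exponent of $t$ in $\LM(F_j)$ is at most $\val F_j+2(k-1)$. Hence $\Wr\neq0$ and
\[
\val\Wr\le v+2d(k-1)+\tbinom d2<v+G.
\]
Write $\Wr=t^{v+g}\Omega$ with $0\le g<G$ and $\Omega(0,X)\ne0$. Up to a scalar, $\Omega(0,X)$ depends neither on the basis nor on $i$.

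Now let $j\le h$. By Lemma~\ref{lem:chain} and $M\ge G$, the value $(\delta^rF_j)(\alpha_i)$ is divisible by $t^{\val F_j+G}$ for every $r$. So after dividing column $j$ by $t^{\val F_j}$, each of its entries is a multiple of $X-\alpha_i$ modulo $t^G$. It follows that $t^g\Omega=t^{-v}\Wr$ is a multiple of $(X-\alpha_i)^h$ modulo $t^G$. As $g<G$, the remainder of $\Omega$ on division by the monic polynomial $(X-\alpha_i)^h$ is divisible by $t$. Setting $t=0$ gives $(X-a_i)^h\mid\Omega(0,X)$.

This holds for every $i$, and the $a_i$ are distinct. Hence $\sum_i\dim H_i\le\deg\Omega(0,X)\le(k+d)d$.
\end{proof}

\subsection{Interpolation}

We now adapt the linear-algebraic decoder of \cite{GW13}. It determines the first $N$ powers of $t$ in a message, up to a small subspace.

\begin{lemma}[Interpolation]\label{lem:interp}
Given subspaces $U_1,\dots,U_n\subseteq K[t]$ with $\sum_i\dim U_i\le\Delta^2/16$, one can compute a subspace $Y\subseteq\cP\bmod t^N$ with $\dim Y\le\Delta/4$ that has the following property. If $F\in K[t,X]$ has $\deg_XF<k$ and $F(\alpha_i)\in U_i$ for at least $A$ indices, then $F\bmod t^N\in Y$.
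\end{lemma}

\begin{proof}
Let $s=\lfloor\Delta/4\rfloor$. We look for $Q_0,\dots,Q_s\in K[t,X]$ of degree at most $s$ in $X$, not all divisible by $t$, such that
\begin{equation}\label{eq:interp}
\sum_{r=0}^sQ_r(\alpha_i)\,D_i^ry\equiv0\pmod{t^M}\qquad\text{for all }i\in[n]\text{ and }y\in U_i.
\end{equation}
It suffices to impose this for $y$ in a basis of $U_i$. With equality in place of congruence, we get a homogeneous linear system over $K(t)$ with $(s+1)^2>\Delta^2/16$ unknowns and at most $\Delta^2/16$ equations. Take a nonzero solution, clear denominators, and remove the common power of $t$. This shows that the $Q_r$ exist. Only their residues modulo $t^M$ matter, so we can find them by solving \eqref{eq:interp} as a linear system over $K$.

Let $\cT F=\sum_rQ_r\,\delta^rF$, and define
\[
Y_0=\{F\in\cP:\deg_tF<M,\ \cT F\equiv0\ (\mathrm{mod}\ t^M)\},\qquad Y=Y_0\bmod t^N.
\]
Let $F$ be as in the statement. By Lemma~\ref{lem:chain} and \eqref{eq:interp}, $(\cT F)(\alpha_i)\equiv0\pmod{t^M}$ for at least $A$ indices. The degree of $\cT F$ in $X$ is at most $k-1+2s<A$, and the differences $\alpha_i-\alpha_j$ are units modulo $t^M$. Hence $\cT F\equiv0\pmod{t^M}$. Since $\cT$ does not decrease $\val$, we get $F\bmod t^M\in Y_0$, and so $F\bmod t^N\in Y$.

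It remains to bound $\dim Y$. Let $\omega$ be the smallest of the monomials $x^r\LM(Q_r)$ with $Q_r\ne0$. Some $Q_r$ has $\val Q_r=0$, so $\wt(\omega)\le0$ by \eqref{eq:wt}. The polynomial
\[
\Gamma(z)=\sum_{r:\ x^r\LM(Q_r)=\omega}\lc(Q_r)\,\Gamma_r(z)
\]
has degree at most $s$. It is nonzero because the $\Gamma_r$ have distinct degrees.

Let $F\in Y_0$ satisfy $\val F<N$. By Lemma~\ref{lem:leading}, the coefficient of $\omega\LM(F)$ in $\cT F$ is $\lc(F)\,\Gamma(\zeta(F))$. This monomial has weight less than $N$ by \eqref{eq:wt}, and its degree in $X$ is at most $2s+k-1<n$. So its exponent of $t$ is less than $N+2n=M$, and its coefficient in $\cT F$ must vanish. Thus $\Gamma(\zeta(F))=0$.

Choose a subspace of $Y_0$ that maps isomorphically onto $Y$, and a basis of it with distinct leading monomials. Each basis element has $\val<N$, so the basis gives $\dim Y$ distinct roots of $\Gamma$. Hence $\dim Y\le s$.
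\end{proof}

\subsection{Putting it together}

We need a way to shrink a subspace without losing solutions.

\begin{lemma}[Shrinking]\label{lem:shrink}
Given a space $W$ of dimension at most $n$ and subspaces $T_1,\dots,T_n\subseteq W$, one can compute a subspace $V\subseteq W$ that contains every vector lying in at least $A$ of the $T_i$, and that satisfies
\[
A\dim V\le\sum_i\dim(V\cap T_i).
\]
\end{lemma}

\begin{proof}
Start with $V=W$. Suppose the inequality fails. By counting dimensions, there are linear functionals $\varphi_0,\dots,\varphi_{A-1}$ on $V$, not all zero, such that $\sum_ja_i^j\varphi_j$ vanishes on $V\cap T_i$ for every $i$. If $w\in V$ lies in at least $A$ of the $T_i$, then the polynomial $\sum_j\varphi_j(w)z^j$ has $A$ distinct roots, so every $\varphi_j(w)$ is zero. Replace $V$ by the proper subspace $\bigcap_j\ker\varphi_j$ and repeat.
\end{proof}

\begin{prop}\label{prop:subspace}
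Given lists $\tilde S_1,\dots,\tilde S_n\subseteq K[t]$ of polynomials of degree less than $m$, with total size $\sigma\le\Delta^3/(64n)$, one can compute a subspace $W\subseteq\cP$ of dimension at most $\Delta/32$ that contains all solutions.
\end{prop}

\begin{proof}
Let $d_0=\Delta^2/(32n)\le\Delta/32$. For $\nu=0,1,\dots,m$, we compute a subspace $W_\nu\subseteq\cP\bmod t^\nu$ of dimension at most $d_0$ that contains $F\bmod t^\nu$ for every solution $F$. Then $W=W_m$ is as required. We start with $W_0=\{0\}$. Given $W_\nu$ with $\nu<m$, we obtain $W_{\nu+1}$ in three steps.

\emph{Step 1: extend.} Let
\[
U_i=t^{-\nu}\Big(\big(\Span\tilde S_i+\{w(\alpha_i):w\in W_\nu\}\big)\cap t^\nu K[t]\Big).
\]
Then $\sum_i\dim U_i\le\sigma+nd_0\le\Delta^2/16$. Let $Y$ be the subspace given by Lemma~\ref{lem:interp}, and let $W'=W_\nu+t^\nu Y$. We have $W'\subseteq\cP$ because $\nu+N\le\lambda$, and $\dim W'\le\Delta/32+\Delta/4\le\Delta/2$.

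Write a solution as $F=w+t^\nu F_1$ with $w=F\bmod t^\nu\in W_\nu$. If $F(\alpha_i)\in\tilde S_i$, then $F_1(\alpha_i)\in U_i$. So $F_1\bmod t^N\in Y$, and therefore $F\bmod t^{\nu+N}\in W'$.

\emph{Step 2: find a gap.} Polynomials with distinct valuations are linearly independent. So $\val$ takes at most $n$ values on $W'\setminus\{0\}$, and we can list them by Gaussian elimination. Among the $n+1$ numbers $\nu+1+jG$ with $0\le j\le n$, choose $\nu'$ such that none of these values lies in $[\nu',\nu'+G)$. Note that $\nu'+G\le\nu+N$.

Let $W''=W'\bmod t^{\nu'+G}$. It contains $F\bmod t^{\nu'+G}$ for every solution $F$. By the choice of $\nu'$, every nonzero element of $W''$ has valuation less than $\nu'$.

\emph{Step 3: shrink.} Define
\begin{align*}
H_i&=\{F\in W'':F(\alpha_i)\in t^{\nu'+G}K[t]\},\\
T_i&=\{F\in W'':F(\alpha_i)\in\Span\tilde S_i+t^{\nu'+G}K[t]\}.
\end{align*}
The truncation of each solution lies in at least $A$ of the $T_i$. Let $V\subseteq W''$ be the subspace given by Lemma~\ref{lem:shrink}, which contains all of these truncations. By Step 2, every nonzero $F\in H_i$ has $\val F(\alpha_i)\ge\val F+G$. So Lemma~\ref{lem:design} applies to $V$ and the subspaces $V\cap H_i$. Since $\dim(V\cap T_i)\le\dim(V\cap H_i)+|\tilde S_i|$, we obtain
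\[
A\dim V\le\sum_i\dim(V\cap T_i)\le(k+\Delta/2)\dim V+\sigma.
\]
Hence $\dim V\le2\sigma/\Delta\le d_0$. Set $W_{\nu+1}=V\bmod t^{\nu+1}$.

Each step is linear algebra over $K$ on vectors of length $\poly(n)$.
\end{proof}

\section{Achieving Polynomial Running Time}

It remains to find the solutions inside the subspace. The following result does this for an arbitrary subspace design.

\begin{prop}[Pruning]\label{prop:prune}
Let $W$ be a space of dimension $d\ge1$ over a finite field, and let $\pi_1,\dots,\pi_n$ be linear maps on $W$ with kernels $H_1,\dots,H_n$. Suppose that, for some $\kappa\ge0$,
\begin{equation}\label{eq:design}
\sum_i\dim(V\cap H_i)\le\kappa\dim V\qquad\text{for all subspaces }V\subseteq W.
\end{equation}
Let $\gamma\ge1/n$, and let $A$ be an integer with $\kappa+3\gamma n\le A\le n$. Given lists $S_1,\dots,S_n$ of size at most $\ell$, where $\ell\ge1$, a randomized algorithm outputs, with probability at least $1-2^{-n}$, all $w\in W$ with $\pi_i(w)\in S_i$ for at least $A$ indices. Its running time is $(2d\ell)^{O(\gamma^{-1}\log^2(2/\gamma))}$ times a polynomial in the input length.
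\end{prop}

We use the notation of the proposition in the next two subsections.

\subsection{Closed subspaces}

Let $\mu=\lceil\kappa+\gamma n\rceil$, so that $\kappa+\gamma n\le\mu\le A-\gamma n$. For $V\subseteq W$, define
\[
\Phi(V)=\sum_i\dim(V\cap H_i)-\mu\dim V.
\]
By \eqref{eq:design},
\begin{equation}\label{eq:phi}
-n\dim V\le\Phi(V)\le-\gamma n\dim V.
\end{equation}
Since $(V+V')\cap H_i$ contains $(V\cap H_i)+(V'\cap H_i)$, the function $\Phi$ is supermodular:
\begin{equation}\label{eq:super}
\Phi(V+V')+\Phi(V\cap V')\ge\Phi(V)+\Phi(V').
\end{equation}

\begin{defn}
A subspace $V\subseteq W$ is \emph{closed} if $\Phi(V')\le\Phi(V)$ whenever $V\subseteq V'\subseteq W$. A coset $w+V$ is \emph{consistent} if $\pi_i(w+V)$ meets $S_i$ for at least $A$ indices $i$.
\end{defn}

Both $W$ and $\{0\}$ are closed, and consistency can be tested by linear algebra. The next lemma applies the entropy method of \cite{BCDZ26} to the quotient $W/V$.

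\begin{lemma}\label{lem:count}
A closed subspace has at most $\Lambda:=(2\ell)^{1/\gamma}$ consistent cosets.
\end{lemma}

\begin{proof}
Let $V$ be closed, and let $\bar\pi_i:W/V\to\pi_i(W)/\pi_i(V)$ be the induced map. Its kernel is $(H_i+V)/V$. For $V'\supseteq V$, this kernel meets $V'/V$ in a space of dimension $\dim(V'\cap H_i)-\dim(V\cap H_i)$. The sum of these dimensions over $i$ is
\[
\Phi(V')-\Phi(V)+\mu\dim(V'/V)\le\mu\dim(V'/V).
\]
So the maps $\bar\pi_i$ satisfy the hypothesis of Theorem~\ref{thm:bl} with $c=n-\mu>0$.

Let $\cS$ be the set of consistent cosets. We may assume that $|\cS|>\ell$. For $z$ uniform in $\cS$, Theorem~\ref{thm:bl} gives
\[
\sum_i\Ent(z\mid\bar\pi_i(z))=n\,\Ent(z)-\sum_i\Ent(\bar\pi_i(z))\le\mu\log|\cS|.
\]
Let $p_i$ be the probability that $\pi_i(z)$ meets $S_i$, so that $\sum_ip_i\ge A$. This event is determined by $\bar\pi_i(z)$. Conditioned on it, $z$ is uniform on $p_i|\cS|$ cosets and $\bar\pi_i(z)$ takes at most $\ell$ values. Hence
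\[
\Ent(z\mid\bar\pi_i(z))\ge p_i\log(p_i|\cS|/\ell)\ge p_i\log(|\cS|/\ell)-1.
\]
Summing over $i$ gives $A\log(|\cS|/\ell)-n\le\mu\log|\cS|$. Therefore
\[
\gamma n\log|\cS|\le(A-\mu)\log|\cS|\le n\log(2\ell).\qedhere
\]
\end{proof}

Every subspace lies in a closed subspace that is not much larger, and we can compute one. The reduction in the proof is of the kind that links Brascamp--Lieb inequalities to non-commutative rank in \cite{GGOW18}.

\begin{lemma}\label{lem:closure}
Given a closed subspace $V$ and a subspace $H\subseteq V$, one can compute in polynomial time a closed subspace $V'$ with $H\subseteq V'\subseteq V$ and $\dim V'\le\gamma^{-1}\dim H$.
\end{lemma}

\begin{proof}
Let $V'$ maximize $\Phi$ among the subspaces between $H$ and $V$. The bound on $\dim V'$ follows from $\Phi(V')\ge\Phi(H)$ and \eqref{eq:phi}. If $V''\supseteq V'$, then
\[
\Phi(V'')\le\Phi(V''\cap V)+\Phi(V''+V)-\Phi(V)\le\Phi(V''\cap V)\le\Phi(V').
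\]
These steps use \eqref{eq:super}, the closedness of $V$, and the choice of $V'$, in that order. So $V'$ is closed.

To compute $V'$, let $B=V/H$ and $B_i=((V\cap H_i)+H)/H$. Writing $B'=V'/H$, we have
\[
\Phi(V')-\Phi(H)=\Psi(B'):=\sum_i\dim(B'\cap B_i)-\mu\dim B'.
\]
So we must maximize $\Psi$ over the subspaces of $B$. For $i\in[n]$ and $j\in[\mu]$, let $\beta_{ij}:B_1\oplus\dots\oplus B_n\to B^{\mu}$ place the $i$-th component of its input in the $j$-th copy of $B$, with zeros elsewhere.

For a subspace $Z$ of the domain, let $B_Z\subseteq B$ be the span of all components of its elements. Then $\sum_{i,j}\beta_{ij}(Z)=B_Z^{\mu}$ and $Z\subseteq\bigoplus_i(B_Z\cap B_i)$. Hence
\[
\dim Z-\dim\sum_{i,j}\beta_{ij}(Z)\le\Psi(B_Z).
\]
Conversely, for any $B'\subseteq B$, the choice $Z=\bigoplus_i(B'\cap B_i)$ makes the left side at least $\Psi(B')$. So if $Z$ is the subspace returned by Theorem~\ref{thm:iqs}, then $B_Z$ maximizes $\Psi$.
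\end{proof}

\subsection{The pruning algorithm}

Let $b=\lceil\gamma^{-1}\ln(2/\gamma)\rceil$, so that $(1-\gamma)^b\le\gamma/2$. The algorithm keeps a closed subspace $V$ and a set $\cL$ of its cosets.

\begin{alg}[\texttt{Prune}]\label{alg:prune}
Set $V\gets W$ and $\cL\gets\{W\}$. While $V\ne\{0\}$, do the following.
\begin{enumerate}
\item Choose $i_1,\dots,i_b\in[n]$ independently and uniformly. Let $H=V\cap H_{i_1}\cap\dots\cap H_{i_b}$. If $\dim H>(\gamma/2)\dim V$, halt with empty output.
\item Compute $V'$ from $V$ and $H$ by Lemma~\ref{lem:closure}. Set $\cL'\gets\emptyset$.
\item For each coset in $\cL$ and each $(y_1,\dots,y_b)\in S_{i_1}\times\dots\times S_{i_b}$, look for $w$ in the coset with $\pi_{i_j}(w)=y_j$ for all $j$. If $w$ exists and $w+V'$ is consistent, add $w+V'$ to $\cL'$, unless it is already there.
\item Set $V\gets V'$ and $\cL\gets\cL'$.
\end{enumerate}
Output the vectors $w$ with $\{w\}\in\cL$.
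\end{alg}

In Step 3, $w$ is unique modulo $H\subseteq V'$, so the coset $w+V'$ is well defined.

\begin{proof}[Proof of Proposition~\ref{prop:prune}]
Each completed round has $\dim V'\le\gamma^{-1}\dim H\le\frac12\dim V$, so there are at most $\log(2d)$ rounds. The subspace $V$ is always closed, so $|\cL|\le\Lambda$ by Lemma~\ref{lem:count}. One run therefore takes time $\Lambda\ell^b$ times a polynomial in $b$, $\Lambda$, and the input length. Every vector in the output has the required agreement.

Fix $w$ whose agreement set $I=\{i:\pi_i(w)\in S_i\}$ has size at least $A$. Let $B\subseteq W$ be a nonzero subspace. By \eqref{eq:design}, the number of $i$ with $\dim(B\cap H_i)>(1-\gamma)\dim B$ is at most $\kappa/(1-\gamma)$. This is at most $\kappa+\gamma n$, since $\kappa\le(1-\gamma)n$. So with probability at least $\gamma$, a uniform index $i$ satisfies
\[
i\in I\qquad\text{and}\qquad\dim(B\cap H_i)\le(1-\gamma)\dim B.
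\]
The same is true for $B=\{0\}$.

Apply this to $i_1,\dots,i_b$ in turn, with $B$ the intersection formed so far. With probability at least $\gamma^b$, all of them lie in $I$ and the algorithm does not halt in Step 1. In that case, $w+V\in\cL$ implies $w+V'\in\cL'$. So one run outputs $w$ with probability at least
\[
\gamma^{b\log(2d)}=(2d)^{-b\log(1/\gamma)}.
\]
We make $\lceil(2d)^{b\log(1/\gamma)}(n+\log\Lambda)\rceil$ independent runs and take the union of the outputs. Then $w$ is missed with probability at most $2^{-n}/\Lambda$. By Lemma~\ref{lem:count} with $V=\{0\}$, there are at most $\Lambda$ such vectors $w$. A union bound completes the proof.
\end{proof}

\begin{rmk}
Proposition~\ref{prop:prune} also applies to the span of the affine space that the decoder of \cite{GW13} outputs for a folded RS code. There \eqref{eq:design} holds by \cite{GK16}. For a fixed gap $\eps$ to capacity and folding parameter a large enough multiple of $\ell/\eps^2$, this gives list recovery in time polynomial in both $n$ and $\ell$.
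\end{rmk}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:recovery}]
Let $A=\lceil k+\eps n\rceil$ and $\Delta=A-k\ge\eps n$. We may assume that $A\le n$ and that some list is nonempty, since otherwise there is nothing to output. The latter implies $\eps^3n^2\ge64$, and hence $\eps n\ge8$.

Apply Lemma~\ref{lem:lift} to obtain $\theta$ and lists $\tilde S_i$. By their construction, the entries of these lists have degree less than $m$. Their total size is at most $\eps^3n^2/64\le\Delta^3/(64n)$. So Proposition~\ref{prop:subspace} gives a subspace $W\subseteq\cP$ of dimension at most $\Delta/32$ that contains all solutions. If $W=\{0\}$, we only need to test the zero codeword.

Otherwise, let $\pi_i(F)=F(\alpha_i)\in K[t]$ for $F\in W$. Lemma~\ref{lem:design}, applied to each subspace of $W$, gives \eqref{eq:design} with $\kappa=k+\Delta/32$. Let $\gamma=\eps/4$. Then $\gamma\ge1/n$ and $A-\kappa\ge3\gamma n$. Proposition~\ref{prop:prune}, with $d\le n$ and $\ell=n^2$, finds all solutions within the stated time and probability.

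For each $F$ found, reduce it modulo $E$, divide by $\theta$, and output the resulting codeword if it has the required agreement. By Lemma~\ref{lem:lift}, every codeword with that agreement arises in this way.
\end{proof}

The reduction to list recovery below is a variant of the one in \cite{BCWY25}. We guess a coarse alignment first, in order to make the lists short enough.

\begin{lemma}\label{lem:insdel}
Fix $\eps\in(0,1)$ and $C\ge1$, and consider a code of Definition~\ref{def:code}. Given a word $y$ of length at most $Cn$, one can find all codewords $c$ with $\LCS(c,y)\ge k+\eps n$, with probability at least $1-2^{-n}$, in time $O_{\eps,C}(1)\cdot n^{O_\eps(1)}\poly(\log q)$.
\end{lemma}

\begin{proof}
Let $\rho=\lceil512C/\eps^3\rceil$. If $n<\rho$, try all of the constantly many ways to match $k$ coordinates with $k$ received symbols, and interpolate.

Assume $n\ge\rho$. Split $[n]$ into consecutive intervals $I_1,\dots,I_\rho$ of size at most $2n/\rho$. Split the positions of $y$ into consecutive, possibly empty, intervals $J_1,\dots,J_\rho$ of size at most $2Cn/\rho$. A \emph{staircase} is a path from $(1,1)$ to $(\rho,\rho)$ in which each step increases one coordinate by one. There are at most $4^\rho$ staircases, each with $2\rho-1$ points.

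Given a staircase and $i\in I_u$, let $S_i$ consist of the symbols $y_j$ such that $j\in J_v$ for some point $(u,v)$ of the staircase. Then
\[
\sum_i|S_i|\le2\rho\cdot\frac{2n}{\rho}\cdot\frac{2Cn}{\rho}\le\frac{\eps^3n^2}{64}.
\]
A common subsequence of $c$ and $y$ matches pairs of positions $(i,j)$ that increase in both coordinates. So the pairs $(u,v)$ of intervals containing them lie on one staircase. For that staircase, $c_i\in S_i$ for every matched $i$.

Run the algorithm of Theorem~\ref{thm:recovery} on the lists of each staircase, $2\rho+1$ times each. Keep the codewords with $\LCS(c,y)\ge k+\eps n$, which we test by dynamic programming. The failure probability is at most $4^\rho\cdot2^{-n(2\rho+1)}\le2^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Let $p$ be the least prime greater than $\lambda n$, so that $p=O(n^8)$. Take $K=\F_p$ and the seed $a_i=i$, and construct $E$ by Theorem~\ref{thm:shoup}. Then $\log q=m\log p=O(n^7\log n)$. Now apply Lemma~\ref{lem:insdel}.
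\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $p$ be as above, and let $K$ be the smallest extension of $\F_p$ with $|K|\ge8^nn^2$. Construct $K$ and $E$ by Theorem~\ref{thm:shoup}. Then $\log q=m\log|K|=O(n^8)$.

Choose $a_1,\dots,a_n\in K$ independently and uniformly. Call the choice \emph{good} if the $a_i$ are distinct and $P_{I,J}(a_1,\dots,a_n)\ne0$ for all admissible pairs. There are at most $4^n$ such pairs. By Lemma~\ref{lem:cst} and the Schwartz--Zippel lemma, the choice fails to be good with probability at most
\[
\frac{\binom n2+4^nk(k-1)}{|K|}\le\frac{4^nn^2}{8^nn^2}=2^{-n}.
\]
Output the code of this seed, or of an arbitrary seed if the $a_i$ are not distinct.

Suppose the choice is good. For each admissible pair, $P_{I,J}(\alpha_1,\dots,\alpha_n)$ is a polynomial in $t$ of degree at most $k(k-1)M<m$. Its constant term is $P_{I,J}(a_1,\dots,a_n)\ne0$. It is therefore nonzero modulo $E$. By Lemma~\ref{lem:cst}, the code corrects $n-2k+1$ insdel errors.

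Finally, suppose the code corrects $n-2k+1$ insdel errors, and let $y$ arise from a codeword $c$ by at most that many. Then $y$ has length at most $2n$. At least $2k-1$ symbols of $c$ survive, and $k-1\ge k/2\ge Rn/2$, so
\[
\LCS(c,y)\ge2k-1\ge k+(R/2)\,n.
\]
The decoder runs the algorithm of Lemma~\ref{lem:insdel}, with $\eps=R/2$ and $C=2$, until it finds a codeword within $n-2k+1$ insertions and deletions of $y$. The only such codeword is $c$. Each attempt finds it with probability at least $1-2^{-n}$, so the expected running time is $n^{O_R(1)}$.
\end{proof}

\end{document}
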